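\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}[section]
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\bR}{{\bf R}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\vol}{\operatorname{vol}}
\let\ap=\alpha
\let\ba=\beta
\let\lam=\lambda
\let\da=\delta
\let\Da=\Delta
\let\ka=\kappa
\let\oa=\omega
\let\Oa=\Omega
\let\eps=\varepsilon

\begin{document}

\title{On the finitary Bernoulli property of ergodic automorphisms of compact abelian groups}
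\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $K$ be a compact metrizable abelian group and $\ap$ be an ergodic automorphism of $K$. We show that $\ap$ is isomorphic to a Bernoulli shift by a map which is a homeomorphism between sets of full measure. This answers a question of Lind. The result is already new for toral automorphisms having an eigenvalue of modulus one. More generally, we prove that skew products with $\ap$ split finitarily. It follows that entropy classifies the ergodic automorphisms of tori and solenoids up to finitary isomorphism.
\end{abstract}

\section{Introduction}

This article concerns ergodic automorphisms of compact abelian groups. Such groups are taken to be metrizable, are written additively and carry their normalized Haar measures. Automorphisms are continuous, and characters take values in $\T=\R/\Z$.

Raja \cite{Ra}, extending a theorem of Berend, proved that an ergodic $\Z^d$-action by automorphisms of a compact group contains an ergodic automorphism when the center of the action has the descending chain condition. The use of such a result depends on how much is known about a single ergodic automorphism. As a measure-preserving map it is a Bernoulli shift, by Katznelson \cite{Ka} for tori and by Lind \cite{Li2} and Miles and Thomas \cite{MT} in general. These isomorphisms come from Ornstein theory and ignore the topology of the group. The following notion takes the topology into account (cf. \cite{DK}).

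\begin{definition}
A map from a Polish space with a Borel probability measure to a Polish space is \emph{finitary} if its restriction to some set of full measure is continuous. A set is finitary if its indicator function is. A \emph{system} $(\Oa,S)$ is such a space with an invertible measure-preserving map $S$ such that $S$ and $S^{-1}$ are finitary. An isomorphism of systems is a \emph{finitary isomorphism} if both it and its inverse are finitary.
\end{definition}

A \emph{Bernoulli shift} is the shift on $A^\Z$ with a product measure, the alphabet $A$ being compact and metrizable. We use two known results about these.

\medskip
\noindent{\bf Keane--Smorodinsky Theorem} \cite{KS1}{\bf :} Bernoulli shifts on finite alphabets with equal entropy are finitarily isomorphic.

\medskip
\noindent{\bf Rudolph's Theorem} \cite{Ru}{\bf :} A mixing Markov chain with countably many states, finite entropy and exponentially decaying return times is finitarily isomorphic to a Bernoulli shift on a finite alphabet.

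\medskip
The next two examples show where the difficulty lies for group automorphisms.

\begin{example}
A hyperbolic automorphism of a torus has a Markov partition (cf. \cite{Bo}). Hence it is finitarily isomorphic to a finite mixing Markov chain, and so to a Bernoulli shift (cf. \cite{KS2}).
\end{example}

\begin{example}\label{salem}
Let $\ap$ be the automorphism of $\T^4$ given by the companion matrix of $t^4-t^3-t^2-t+1$. It is ergodic, but it rotates an invariant plane. Points differing by a small vector of this plane stay at a constant distance for ever. There are no non-zero homoclinic points (cf. \cite{LS}), and fine smooth partitions are never weak Bernoulli (cf. \cite{Li4}), let alone Markov. Multiplication by $2$ on the dual of $\Q$ has a similar isometric direction at every odd prime.
\end{example}

Lind raised the question whether ergodic group automorphisms, and in particular those of Example \ref{salem}, are finitarily isomorphic to Bernoulli shifts (cf. \cite{Li4} and \cite{Li5}). He verified a necessary condition, the exponential decay of return times to open sets. He also proved that skew products with ergodic automorphisms split measurably \cite{Li2}, and that they split finitarily for hyperbolic toral automorphisms \cite{Li3}. To our knowledge the question has remained open even for $\T^4$.

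\begin{definition}
A \emph{base} is an ergodic system $(\Oa,S)$ which is non-atomic or is a single point. For an automorphism $\ap$ of $K$ and a finitary map $a\colon\Oa\to K$, the \emph{skew product} $\Oa\times_aK$ is the product measure space with the map
$$T(\oa,y)=(S\oa,\ap y+a(\oa)).$$
It \emph{splits with fiber} $B$ if there is a finitary isomorphism from it onto the direct product $\Oa\times B$ which preserves the coordinate $\oa$.
\end{definition}

In this article we prove that for every ergodic automorphism $\ap$ of a compact abelian group there is a Bernoulli shift $B$ such that all skew products with $\ap$ split with fiber $B$ (Theorem \ref{main}). Taking the base to be a point answers Lind's question. For tori and solenoids $B$ has a finite alphabet.

Section 2 prepares a reduction to the case where the dual of $K$ lies in a global field. That case occupies Sections 3 to 5. We first cut unstable leaves into nested tiles of exactly prescribed volumes. We then select return times so that the number of returns of each length does not depend on the position in the isometric directions. This produces an independent sequence of symbols, which need not determine that position. Finally we recode a few symbols so that it does.

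Three known ideas are used along the way. Boundaries are corrected as in the construction of Markov partitions \cite{Bo}. The return structure is a tower of the kind introduced by Young \cite{Yo}. The inverse map is obtained by coupling from the past, as in \cite{PW}.

\section{Skew products}

We use some elementary facts without comment. Countable products and uniform limits of finitary maps are finitary, and so are compositions with non-singular finitary maps. If $\phi$ is a real finitary function, then $\{\phi<s\}$ is finitary for all but countably many $s$. A non-atomic probability measure on a compact metrizable space is finitarily isomorphic to Lebesgue measure on $[0,1]$, as one sees from refining partitions with null boundaries.

A skew product with an ergodic automorphism is ergodic, and hence is again a base. Indeed, the fiberwise Fourier coefficients of an invariant $L^2$-function have constant norm along each orbit of characters, and the non-trivial orbits are infinite.

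\begin{lemma}\label{section}
A continuous surjective homomorphism $K'\to K$ of compact abelian groups has a section which is finitary for any given probability measure on $K$.
\end{lemma}

\begin{proof}
Obtain the dual of $K'$ from that of $K$ by adjoining one character at a time. At each step the value of the new character is either unconstrained, in which case we take it to be $0$, or is a root of a finitary $\T$-valued function already defined. In the second case use a branch of the root whose cut has probability zero.
\end{proof}

Let $\bR=\Z[t^{\pm1}]$. The dual $M$ of $K$ is a countable $\bR$-module, with $t\chi=\chi\circ\ap$. The automorphism is ergodic if and only if every $t^n-1$, $n\ge1$, is injective on $M$.

\begin{definition}
A non-zero $\bR$-module is of \emph{global type} if it embeds in $\F_p(t)$, or in a number field generated by an element $t\neq0$ that is not a root of unity. It is of \emph{free type} if it embeds in the field $\Q(t)$ of rational functions.
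\end{definition}

\begin{lemma}\label{filt}
If $\ap$ is ergodic, then $M$ is the union of a finite or infinite chain $0=M_0\subset M_1\subset\cdots$ of submodules whose successive quotients are of global or free type. Each quotient of free type can be mapped onto a module of global type, with kernel of free type.
\end{lemma}

\begin{proof}
Let $\Phi$ be the multiplicative set generated by the polynomials $t^n-1$. Then $M$ embeds in $\Phi^{-1}M$. This is a countable module over the Noetherian ring $\Phi^{-1}\bR$, so it is the union of a chain with quotients $\Phi^{-1}(\bR/\mathfrak p)$, where the primes $\mathfrak p$ avoid $\Phi$. Every maximal ideal of $\bR$ has finite index and so meets $\Phi$. Thus $\mathfrak p$ is zero, or is generated by a prime number or by a non-cyclotomic irreducible polynomial. Now intersect the chain with $M$.

A quotient of free type lies in $\Phi^{-1}\bR$, hence in the discrete valuation ring $\bR_{(2)}$. After division by a power of $2$ it has non-zero image in the residue field $\F_2(t)$.
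\end{proof}

Modules of free type are easily handled when the base supplies markers.

\begin{proposition}\label{free}
Let the dual $M$ of $Y$ be of free type. Suppose the base $\Oa$ has a non-trivial Bernoulli shift on $\{0,1\}$ as a finitary factor. Then $\Oa\times_aY$ splits with fiber $[0,1]^\Z$.
\end{proposition}

\begin{proof}
Let $S_1\subset S_2\subset\cdots$ be non-empty finite sets with union $M\setminus\{0\}$. After multiplication by a common denominator, $S_m$ consists of integer polynomials of degree at most $c_m$, and we take $c_m$ strictly increasing. For an interval $I\subset\Z$, the group generated by the sets $t^nS_m$, $n\in I$, has rank between $|I|$ and $|I|+c_m$. Intervals separated by gaps longer than $c_m$ give groups whose sum is direct.

Read the $0$--$1$ sequence from $\oa$ and delete the runs of zeros longer than $2c_m$. Call the remaining intervals $m$-islands. Almost surely they are finite, and every site lies in an $m$-island for large $m$. The order of an island $I$ is the least $m$ for which it is an $m$-island. If the order is $m>1$, then $I$ consists of $(m-1)$-islands $I_1,\dots,I_k$, with $k\ge2$, and of the gaps between them. The sites of these gaps are called the new sites of $I$. If the order is $1$, all sites of $I$ are new and $k=0$. Each site is new for exactly one island.

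Let $y_n$ be the $Y$-coordinate of $T^n(\oa,y)$. For $I$ of order $m$ put $y_I=(\chi(y_n))_{n\in I,\chi\in S_m}$. Note that $\chi(y_n)-(t^n\chi)(y)$ is a finitary function of $\oa$. Hence, given $\oa$, the variables $y_I$ of distinct $m$-islands are independent. Given also $y_{I_1},\dots,y_{I_k}$, the variable $y_I$ is uniform on a coset of a closed subgroup $H$ of $\T^{I\times S_m}$. The coset depends finitarily on these data, and $H$ depends only on the order of $I$ and the $0$--$1$ word on $I$. Since $|I|>\sum_i(|I_i|+c_{m-1})$, the group $H$ has positive dimension.

Use Lemma \ref{section} to translate the coset to $H$. Identify $H$ finitarily with a product of copies of $[0,1]$, one for each new site of $I$. This attaches to the sites independent uniform variables that are independent of $\oa$, and the coding is equivariant and finitary. Each $y_I$ is recovered finitarily by induction on the order, and hence so is $y$.
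\end{proof}

\section{Tiles in unstable leaves}

In Sections 3 to 5 the dual $M$ of $Y$ is of global type, $\F$ is the corresponding global field, and $X=\Oa\times_aY$.

\begin{lemma}\label{model}
We can write $Y=(U\times W)/L$, where $U$ and $W$ are locally compact abelian groups with proper invariant metrics and $L$ is a lattice meeting $U$ trivially. The map $\ap$ lifts to an automorphism preserving $U$, $W$ and $L$. It is Lipschitz on $U$, and for some $\lam>1$,
$$|\ap u|\ge\lam|u|\quad(u\in U),\qquad|\ap w|\le|w|\quad(w\in W).$$
There is a constant $C_0$ such that for $0<\da\le1/2$ we have the following:
\begin{enumerate}
\item[(i)] for every $(u,w)$ there is $l=(l_U,l_W)\in L$ with $|l_U-u|\le\da^{-C_0}$ and $|l_W-w|\le\da$;
\item[(ii)] $W$ has a partition into \emph{$\da$-cells}, which have diameter at most $\da$, non-empty interior and null boundary, and these partitions refine each other as $\da$ decreases;
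\item[(iii)] a ball of radius $\Da\ge\da$ meets at most $C_0(\Da/\da)^{C_0}\log(1/\da)$ of the $\da$-cells;
\item[(iv)] all but a proportion $C_0\eps/\da$ of the points of a $\da$-cell are \emph{$\eps$-deep}, that is, their closed $\eps$-ball lies in the cell.
\end{enumerate}
\end{lemma}

\begin{proof}
See \cite{Ca} and \cite{We} for the facts on adeles used here. Let $V$ consist of the archimedean places of $\F$ and the places where $|t|_v\ne1$. The ring of $V$-integers is the integral closure of the image of $\bR$ in $\F$, so after rescaling we may assume that $M$ contains it. The dual of $\F$ is $\A/\F$, and the annihilator of the $V$-integers is the image of a compact box $O_0$ in the adeles away from $V$. Thus $Y=\A/(\F+O_M)$ for a closed $t$-invariant subgroup $O_M$ of $O_0$. Put
$$U=\prod_{|t|_v>1}\F_v,\qquad W=\prod_{v\in V,\ |t|_v\le1}\F_v\times O_0/O_M .$$
By strong approximation $Y=(U\times W)/L$, where $L$ is a fractional ideal of the $V$-integers. Since $t$ is not a root of unity, there are places with $|t|_v>1$ and places with $|t|_v<1$.

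Choose open boxes $O_0\supset O_1\supset\cdots$ with trivial intersection. Give $O_0/O_M$ an ultrametric whose ball of radius $\da$ is the image of an $O_i$ of index at most $1+\log(1/\da)$. Use maximum metrics on products.

Some compact box maps onto $\A/\F$, and every adelic box of large enough volume contains a multiple of it by an element of $\F^*$. This gives (i). As cells take products of half-open dyadic cubes in the archimedean factor with balls in the ultrametric factor. Then (ii) to (iv) are clear.
\end{proof}

Fix a point in each cell, and let $[w]_\da$ be the point fixed in the $\da$-cell of $w$.

\begin{lemma}\label{small}
After a finitary change of coordinates over $\Oa$, the map $a$ is given by a finitary $W$-valued map of arbitrarily small supremum norm.
\end{lemma}

\begin{proof}
The substitution $y\mapsto y-g(\oa)$ replaces $a$ by $a+\ap g-g\circ S$. If $\Oa$ is a point we can make this zero, since $\ap-1$ is onto.

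Otherwise take a finite subset of $U$ that is $\eps$-dense in $Y$. Take also a finitary set in $\Oa$ of positive measure whose return times are very large; a small ball will do. Let $\oa$ be a point of this set with return time $h$. Choose $u$ finitarily from the finite subset so that the $Y$-coordinate of $T^h(\oa,\ap^{-h}u)$ is within $2\eps$ of $0$. For $0\le i<h$ let $g(S^i\oa)$ be the $Y$-coordinate of $T^i(\oa,\ap^{-h}u)$. The new map $a$ is uniformly small, so it lifts to a small finitary map $(a_U,a_W)$. A second substitution, with $g=-\sum_{n\ge0}\ap^{-n-1}a_U\circ S^n$, removes $a_U$.
\end{proof}

Let $B(\rho)$ be the closed ball of radius $\rho$ about $0$ in $U$. Normalize Haar measure on $U$ by $\vol B(2)=1$, and let $\ba>1$ be the factor by which $\ap$ multiplies it. The set $\ap^{-n}(p+B(\rho))$ is called the \emph{$n$-ball} of radius $\rho$ at $p$.

Let $Q\subset W$ be a small cell, to be chosen below. Let $Q'\subset Q$ be a cell at positive distance from the complement of $Q$. A \emph{state} is a point $\xi=(\oa,w)\in\Oa\times Q$. Put
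$$c_r(\xi)=\ap^rw+\sum_{i=0}^{r-1}\ap^{r-1-i}a(S^i\oa).$$
A \emph{pair} of \emph{level} $r\ge0$ is $v=(r,l)$ with $l\in L$. Its \emph{position} is $\ap^{-r}l_U$ and its \emph{end} is $c_r(\xi)-l_W$. We write $B_v(\rho)$ for the $r$-ball of radius $\rho$ at $l_U$.

If the end lies in $Q$, we call $v$ a \emph{vertex} of $\xi$ and put $\xi_v=(S^r\oa,c_r(\xi)-l_W)$. Thus vertices record the intersections of the forward images of the unstable leaf of $\xi$ with $Q$. The \emph{root} is the vertex $(0,0)$. The vertices $(r',l')$ of $\xi$ with $r'\ge r$ correspond to the vertices $(r'-r,l'-\ap^{r'-r}l)$ of $\xi_v$.

Choose $\rho_0$ with $\vol B(\rho_0)\ge2\vol B(4)$. Choose $n_0$ so that $\sum_{n>2n_0}2\rho_0\lam^{-n}<1$ and $B(\lam^{n_0})$ contains two unit balls more than $6$ apart. We can arrange the following separation property for all states and all $n\geq0$:
\begin{quote}
(S)\quad an $n$-ball of radius $\rho_0$ meets $B_v(\rho_0)$ for at most one vertex $v$ with level in $[n,n+2n_0]$.
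\end{quote}
Indeed, a violation gives a state with a vertex $(r,l)\ne(0,0)$ for which $r\le2n_0$ and $l_U$ is bounded in terms of $n_0$ and $\rho_0$. Since $L$ is countable and there is a contracting place, some $w^*\in W$ satisfies $\ap^rw^*-w^*\neq l_W$ for all $(r,l)\ne(0,0)$. Only finitely many $(r,l)$ matter. So (S) holds when $Q$ is a small cell containing $w^*$ and $a$ is small, as we may assume by Lemma \ref{small}.

\begin{lemma}\label{hit}
There are $m_0,C,\gamma>0$ such that for every state and every $n$:
\begin{enumerate}
\item[(i)] if $m\ge m_0$, each $n$-ball of radius $1/8$ contains $B_v(3)$ for a vertex $v$ of level $n+m$ with end in $Q'$;
\item[(ii)] in an $n$-ball of radius $3$, the points lying in no $B_v(1/4)$, $v$ a vertex with level in $(n,n+k]$, have volume at most $Ce^{-\gamma k}\ba^{-n}$;
\item[(iii)] for every $k$, a subset of $B(1)$ of positive volume misses $B_v(3)$ for all vertices $v$ with level in $[1,k]$.
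\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{model}(i), at any level the points $l_U$ of the vertices with end in $Q'$ come within a fixed distance of every point of $U$. This gives (i).

Let $F_k$ be the set in (ii), and let $F_k^+$ be the union of the $(n+k)$-balls of radius $1/8$ centered in $F_k$. By taking a maximal separated set of centers, we find disjoint balls of this kind that fill a fixed proportion of $F_k^+$. Each contains some $B_v(1/8)$ of level $n+k+m_0$, and this misses $F^+_{k+m_0}$. Since $F^+_{k+m_0}\subset F_k^+$, the volume drops by a fixed factor every $m_0$ steps.

For (iii) we construct nested $in_0$-balls of radius $1$, the $i$-th missing all $B_v(3)$ with level in $[1,(i+1)n_0]$. By (S) we may start with $B(1)$. Again by (S), the $i$-th ball meets at most one $B_v(3)$ from the next $n_0$ levels. By the choice of $n_0$ it contains an $(i+1)n_0$-ball of radius $1$ missing that one.
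\end{proof}

\begin{proposition}\label{tiles}
For each state $\xi$ there is a Borel set $A(\xi)$ with $B(1)\subset A(\xi)\subset B(3)$ and $\vol A(\xi)=1$, having the following properties.
\begin{enumerate}
\item[(i)] For each vertex $v$ of positive level, $B_v(3)$ is contained in $A(\xi)$ or is disjoint from it.
\item[(ii)] There is a constant $\rho_1$ such that, if $v$ has level $r$ and position $u$, the alternative in (i) depends only on which pairs $(r',l')$ with $r'\le r$ and $|\ap^{r'}u-l'_U|\le\rho_1$ are vertices.
\end{enumerate}
\end{proposition}

\begin{proof}
For $0\le s\le\vol B(\rho_0)$ fix a Borel set $E(s)\subset B(\rho_0)$ of volume $s$ which either contains or misses $B(4)$. Let $A_0=B(2)$. To get $A_r$ from $A_{r-1}$, consider each vertex $v=(r,l)$ such that $B_v(\rho_0)$ meets both $A_{r-1}$ and its complement. Replace $A_{r-1}\cap B_v(\rho_0)$ by the set $\ap^{-r}(l_U+E(s))$ of the same volume. These balls are disjoint by (S), so $\vol A_r=1$.

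After step $r$, each $B_v(4)$ of level $r$ lies on one side of $A_r$. By (S) it is not touched in the next $2n_0$ steps. If $B_v(\rho)$ lies on one side before step $r+n$, then $B_v(\rho-2\rho_0\lam^{-n})$ is unchanged by that step. Hence $B_v(3)$ never changes again. In the same way $B(1)\subset A_r\subset B(3)$ for all $r$.

Put $A(\xi)=\liminf A_r$. By Lemma \ref{hit}(ii) the indicators of $A_r$ converge almost everywhere, so $\vol A(\xi)=1$. Finally, whether $u\in A_r$ is determined by the vertex of level $r$ near $u$, if there is one, and by $A_{r-1}$ on the $r$-ball of radius $2\rho_0$ about $u$. Iterating gives (ii) with $\rho_1=\rho_0+2\rho_0\sum_{n\ge0}\lam^{-n}$.
\end{proof}

The \emph{tile} of a vertex $v=(r,l)$ is $A_v=\ap^{-r}(l_U+A(\xi_v))$. It has volume exactly $\ba^{-r}$, and any two tiles are nested or disjoint. A vertex of positive level is a \emph{descendant} if its tile lies in $A(\xi)$. The descendants form a tree under the root, so we may speak of parents and ancestors.

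The volume of a set of pairs of level $r$ will mean $\ba^{-r}$ times its cardinality. Counting vertices with position in $B(3/4)$, as in Lemma \ref{hit}(i), we get $\nu>0$ such that, after enlarging $m_0$,
\begin{equation}\label{nu}
\text{the descendants of any one level $r\ge m_0$ have volume at least $\nu$.}
\end{equation}

\section{A renewal process}

We now choose descendants whose tiles partition $A(\xi)$, in such a way that the number chosen at each level does not depend on $\xi$. Put
$$C_1=2+32/\nu,\qquad\theta=\frac1{16(C_1+2)},\qquad\zeta=\theta/2.$$
The other parameters are chosen in this order: small $\ka,\eta>0$, and then large $m$, $r_0$, $j_0$, $J$, $n_*$, $\ell$. \emph{Constants denoted by $C$ or $c$ never depend on $J$, $n_*$ or $\ell$.} Let
$$\da_j=2^{-(1+\eta)^j},\qquad f_j=\lceil(3C_0+1)\eta\log_2(1/\da_j)\rceil,\qquad\Da_j=2^{f_j+2}\da_{j-1}.$$
Let $D_j$ be the set of points $[w]_{\da_{j+1}}$ with $|w|\le\Da_j$. For large $j$ we have $|D_j|\le\da_j^{-C\eta}$, with $C$ depending only on $C_0$. The word ``first'' refers to fixed enumerations, unless an order is specified.

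\subsection{Protected vertices}

We begin by setting aside some vertices for use in Section 5. Most of them come in twins whose ends differ by nearly a prescribed element of $D_j$.

Let $F$ be a maximal subset of $\ap^mB(1/16)$ with mutual distances greater than $1$. Then $|F|\ge c\ba^m$, with $c$ independent of $m$. A \emph{node} of depth $n$ is a point $p\in U$ together with its $mn$-ball of radius $1/4$. Its possible children are the nodes $\ap^mp+x$, $x\in F$, of depth $n+1$. Their balls are disjoint and lie in the $mn$-ball of radius $1/8$ at $p$.

Call $x$ \emph{good} for the node if the center of the child's ball lies in $B_v(1/2)$ for some vertex $v$ with level in $(mn,m(n+1)]$. The child's ball then lies in $A_v$. By Lemma \ref{hit}(ii), at most $Ce^{-\gamma m}\ba^m$ elements of $F$ fail to be good. So for large $m$, any two nodes of equal depth have at least
$$q=\lfloor e^{-2\ka m}\ba^m\rfloor$$
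good elements in common. We may assume that $q\ge\max(3,\ba^{m/2},e^{-3\ka m}\ba^m)$. Start from the node $0$ of depth $0$ and always use the first $q$ good elements. This attaches a node to each word in the letters $0,\dots,q-1$.

\emph{Twins.} For $j\ge j_0$, assign to the elements $d\in D_j$ distinct words $\mathbf w$ of length $\lceil\log_q|D_j|\rceil$. Fix $j$ and $d$. Let $p$ and $p'$ be the nodes of the words $0^j1\mathbf w0$ and $0^j1\mathbf w1$, and let $n$ be their depth. Let $k$ be least with $\lam^{mk}\ge8\da_{j+1}^{-C_0}$, and put $r_j=m(n+k)$. Take the first $h\in L$ with
$$|h_U-\ap^{mk}(p'-p)|\le\da_{j+1}^{-C_0},\qquad|h_W+d|\le\da_{j+1}.$$
Then $p''=p+\ap^{-mk}h_U$ is within $1/8$ of $p'$.

Grow $k-1$ generations from $p$ and $p''$ in parallel, always using the first $q$ elements that are good for both of two corresponding nodes. The new balls stay inside those of $p$ and $p'$. In the ball of each final node under $p$, take the first vertex $(r_j,l)$ provided by Lemma \ref{hit}(i). For large $j_0$ the pair $(r_j,l+h)$ is also a vertex, and its tile lies in the corresponding final ball under $p''$.

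Name these twins $(j,d,i,0)$ and $(j,d,i,1)$, where $1\le i\le q^{k-1}$ numbers the final node. The last entry is called the \emph{bit}. Changing the bit from $0$ to $1$ adds $-h_W$ to the end.

\emph{Special vertices.} By Lemma \ref{model}(i) there is $m_*$, depending on $J$ but not on $n_*$, with the following property. For every $\da_J$-cell $P\subset Q$, the ball of the word $0^{n_*-1}2$ contains $B_v(3)$ for a vertex of level $r_*=mn_*+m_*$ with end in $P$. Name the first such vertex $\sigma_P$.

Twins and special vertices are called \emph{protected}. We keep only the nodes leading to them, so there are at most $q^n$ nodes of depth $n$. A descendant $v$ of level $r$ is \emph{reserved} if $B_v(3)$ meets the ball of a node of depth $\lfloor r/m\rfloor$, or if $mn_*\le r\le r_*$ and $B_v(3)$ meets the ball of $0^{n_*-1}2$.

\begin{lemma}\label{prot}
For suitable parameters we have the following.
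\begin{enumerate}
\item[(i)] The protected vertices are descendants with disjoint tiles, and their set of names does not depend on $\xi$. Their ancestors other than the root are reserved. Along the path from the root to any of them, consecutive levels differ by less than $2m+m_*$.
\item[(ii)] The reserved and protected vertices of level $r$ have volume at most $Ce^{-2\ka r}$.
\item[(iii)] For each $j$ and $d$, the twins $(j,d,\cdot,\cdot)$ have volume at least $\da_j^{\zeta/20}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The final balls are disjoint and lie in $B(1)$, and each good step supplies an ancestor. This gives (i).

The tiles counted in (ii) lie in bounded enlargements of the balls of depth $\lfloor r/m\rfloor$ or $\lfloor r/m\rfloor-1$, and $q\ba^{-m}\le e^{-2\ka m}$. The special ball adds at most $C\ba^{-mn_*}$, and only for $r\le r_*$. This is at most $e^{-2\ka r_*}$ for large $n_*$.

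The volume in (iii) is
$$2q^{k-1}\ba^{-m(n+k)}\ge q^{-2(n+1)}e^{-3\ka m(k-1)}.$$
Here $q^{n+1}\le q^{j+4}|D_j|$ and $\lam^{m(k-1)}<8\da_{j+1}^{-C_0}$, while $j=o(\log(1/\da_j))$. So for large $j$ the volume is at least $\da_j^{C(\ka+\eta)}$, with $C$ depending only on $C_0$ and $\lam$. Now take $\ka$ and $\eta$ small.
\end{proof}

\subsection{Accepted vertices}

Put $s_0=1$ and $N_r=0$ for $r<r_0$, and define
$$N_r=\lfloor\ka s_{r-1}\ba^r\rfloor\quad(r\ge r_0),\qquad s_r=s_{r-1}-N_r\ba^{-r}.$$
Since $(1-\ka)\ba>1$, we have $s_r\ge(1-\ka)s_{r-1}$ and $s_r\le C(1-\ka)^r$. Choose $r_0\ge m_0$ so large that for $r\ge r_0$ we have $N_r\ge1$ and the bound in Lemma \ref{prot}(ii) is at most $\ka s_{r-1}/4$. Take $j_0$ and $n_*$ so large that all protected vertices have level at least $r_0$.

Let $\ell>2m+m_*$. A descendant is \emph{forced} if its level exceeds that of its parent by at least $\ell$. Give the pairs distinct real \emph{priorities}, which do not depend on $\xi$ and will be specified in Lemma \ref{stable}.

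We accept vertices level by level. A descendant is \emph{alive} if none of its ancestors has been accepted. It is \emph{free} if it is alive and is not forced, reserved or protected. At level $r$ we accept all protected vertices and all alive forced vertices. We then accept free vertices in order of priority until exactly $N_r$ vertices of level $r$ have been accepted.

\begin{lemma}\label{quota}
For small $\ka$ and large $\ell$ this procedure can be carried out for every state. At each level $r\ge r_0$ the free vertices have volume at least $\nu s_{r-1}/8$. The accepted tiles partition $A(\xi)$ up to a null set.
\end{lemma}

\begin{proof}
Take $\ell\ge r_0$, so that nothing is accepted below level $r_0$. Protected vertices are always alive by Lemma \ref{prot}(i). Suppose the procedure has reached level $r\ge r_0$. For $n<r$ call the points of $A(\xi)$ outside the accepted tiles of level at most $n$ the $n$-survivors. They have volume $s_n$.

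Consider the $n$-survivors whose last tile up to level $n$ has level $n-i$. Such tiles consist of $(n-i)$-survivors. By Lemma \ref{hit}(ii) these points have volume at most
\begin{equation}\label{age}
Ce^{-\gamma i}s_{n-i}\le Ce^{-\gamma i/2}s_n,
\end{equation}
provided $1-\ka\ge e^{-\gamma/2}$. Here $C$ does not depend on $\ka$. Taking $n=r-1$ and summing over $i\ge\ell-1$, we see that for large $\ell$ the alive forced vertices of level $r$ have volume at most $\ka s_{r-1}/4$. Together with the protected vertices they therefore number at most $N_r$.

Now take $n=r-m_0$. By \eqref{age} there is $i_0$, independent of $\ka$, such that the alive unaccepted tiles with level in $[n-i_0,n]$ cover volume at least $s_n/2$. Here the root counts as alive. By \eqref{nu} their descendants of level $r$ have volume at least $\nu s_n/2$. Those which are not alive have volume at most $((1-\ka)^{-i_0-m_0}-1)s_{r-1}$. So for small $\ka$ the alive vertices have volume at least $\nu s_{r-1}/4$, and the free ones at least $\nu s_{r-1}/8$. We take $\ka\le\nu/16$, so there are enough of them. The last assertion holds since $s_r\to0$.
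\end{proof}

It remains to name the unprotected accepted vertices of level $r$. Their number $N'_r\ge N_r/2$ does not depend on $\xi$, and we use the names $(r,0),\dots,(r,N'_r-1)$. Give each pair of level $r$ an \emph{address} in $\{0,\dots,N'_r-1\}$, again independent of $\xi$.

At stage $k=0,1,\dots$ divide the names into consecutive blocks of size $2^k$, the last possibly shorter. In each block, match as many unnamed vertices with address in the block as possible to unused names of the block, in a fixed order. Once there is a single block, all vertices have been named.

Let $\Sigma$ be the set of all names, which we call \emph{symbols}. The \emph{length} $r(\sigma)$ of a symbol is the level of its vertex. For every state, $\Sigma$ is in bijection with the accepted vertices, and $\pi(\sigma)=\ba^{-r(\sigma)}$ is a probability on $\Sigma$. Up to any given level, the whole construction depends only on finitely many conditions saying that the end of a pair lies in a given cell. Hence the vertex named $\sigma$ is a finitary function of $\xi$.

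\begin{proposition}\label{renew}
There is a finitary set $X_1\subset X$ of positive measure whose points are written uniquely as $(\oa,(u,w)+L)$, with $\xi=(\oa,w)$ a state and $u\in A(\xi)$. It has the following properties.
\begin{enumerate}
\item[(i)] If $u$ lies in the tile of the accepted vertex $v=(r,l)$, then the first return to $X_1$ occurs at time $r$ and has coordinates $(\xi_v,\ap^ru-l_U)$.
\item[(ii)] Let $\xi_n=(\oa_n,w_n)$ be the state at the $n$-th return, $n\in\Z$, and let $z_n$ be the name of the vertex leading to the next return. The $\sigma$-algebra $\cF_n$ generated by $\xi_n$ contains all earlier states and symbols. The symbol $z_n$ has law $\pi$ and is independent of $\cF_n$.
\item[(iii)] The law of $\xi_n$ has density at most $C$ on $\Oa\times Q$, and the law of $\oa_n$ is the given measure on $\Oa$.
\end{enumerate}
\end{proposition}

\begin{proof}
By (S) the set $X_0=\{(\xi,u):u\in A(\xi)\}$ embeds in $X$. It is finitary, because almost every $u$ is interior to some $B_v(1)$ and Proposition \ref{tiles}(ii) applies. The future visits of $(\xi,u)$ to $X_0$ correspond to the descendants whose tiles contain $u$. Since tiles are nested or disjoint, the past visits, with their states and vertices, are the same for all $u\in A(\xi)$.

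Call a visit forced if the previous visit was at least $\ell$ steps earlier. By Lemma \ref{hit}(iii) and ergodicity, almost every orbit has infinitely many forced visits in both directions. Select all of them. After each selected visit, select the visit given by the accepted tile containing $u$. This never skips a forced visit, since alive forced vertices are accepted.

Let $X_1$ be the set of selected visits. It is finitary, since one need only look back to the last forced visit, and membership in it depends only on $\xi$. So, given $\xi$, the point $u$ is uniform on $A(\xi)$. This proves (i) and (ii).

By Kac's formula $X_1$ has measure $1/\sum rN_r\ba^{-r}$, which gives the density bound. The density $\phi$ of $\oa_0$ satisfies $\phi=\sum N_r\ba^{-r}\phi\circ S^{-r}$. By strict convexity of the $L^2$-norm, $\phi$ is invariant under $S^r$ for all $r\ge r_0$. Hence it is constant.
\end{proof}

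\subsection{Stability}

We need to know that most symbols keep their meaning when the state is moved slightly. Put $r(\da)=\lceil8\theta\ka^{-1}\log(1/\da)\rceil$. Let $\cB(\xi,\da)$ be the set of states $\xi'$ with $|c_r(\xi')-c_r(\xi)|\le\da$ for $0\le r\le r(\da)$. It contains every state $(\oa,w')$ with $|w'-w|\le\da$.

A symbol is \emph{$\da$-stable} for $\xi$ if it names the same pair for all $\xi'\in\cB(\xi,\da)$, and the same is true of its twin if it has one.

\begin{lemma}\label{stable}
The priorities and addresses can be chosen so that, for all $\da\in\{2^{-1},2^{-2},\dots\}$, the probability that $z_n$ is not $\da$-stable for $\xi_n$ is at most $C\da^\theta$.
\end{lemma}

\begin{proof}
Choose the priorities uniformly in $[0,1]$ and the addresses uniformly, all independently. Fix $\xi$ and $\da$, and consider only levels up to $r(\da)$. Call anything \emph{doubtful} if it is not constant on $\cB(\xi,\da)$.

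\emph{Geometry.} By the geometry of a pair we mean the following data: whether it is a descendant and, if so, its ancestors, whether it is reserved or protected, and its name if it is protected. A pair is \emph{critical} if the $\da$-ball about its end meets both $Q$ and its complement, or both $Q'$ and its complement. Let $g_0$ be the volume of the critical pairs with position in $B(\rho_1+3)$, summed over the levels. Since $T$ preserves measure, each level contributes at most $C\da$ to $\int g_0\,d\xi$.

Suppose that the descent or the ancestors of a pair of level $r$ are doubtful. By Proposition \ref{tiles}(ii) its position lies in $B_{v'}(\rho_1)$ for a critical pair $v'$ of level at most $r$. Since $L$ is discrete, such pairs have volume at most $Cg_0$.

Next consider a node which is constant on $\cB(\xi,\da)$, along with the choices leading to it, but whose children or final twin vertex are doubtful. There is then a critical pair in the next $m$ levels near this node or near its parallel node. Each critical pair is near boundedly many such nodes, so their balls have total volume at most $Cg_0$. Every doubtful reservation or protection occurs in a bounded enlargement of one of these balls, with one exception.

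The exception is the choice of the special vertices in a ball that is itself constant. Put $g_*=\ba^{-mn_*}$ if this choice is doubtful, and $g_*=0$ otherwise. Doubt requires a pair of level $r_*$ in that ball whose end is within $\da$ of two $\da_J$-cells, one of them in $Q$. So $\int g_*\,d\xi\le\min(\ba^{-mn_*},C_J\da)$, with $C_J$ independent of $n_*$. For large $n_*$ this is at most $\da^{1/2}$ for every $\da$.

Thus at each level the pairs with doubtful geometry have volume at most $g=C(g_0+g_*)$, and $\int g\,d\xi\le C\da^{1/2}$.

\emph{Acceptance.} Let $E_r$ be the volume of the pairs of level at most $r$ whose acceptance is doubtful. Consider a pair of level $r$ with constant geometry. If it is doubtful whether it is alive, then it has an ancestor whose acceptance is doubtful. So such pairs have volume at most $E_{r-1}$. For large $\ell$ the forced ones among them have volume at most $\ka E_{r-1}$, because by Lemma \ref{hit}(ii) the forced vertices of a given level fill at most a proportion $Ce^{-\gamma\ell}$ of any larger tile.

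Let $H$ be the set of pairs of level $r$ whose acceptance is compulsory for some but not all states in $\cB(\xi,\da)$. Let $D$ be the set of pairs whose freedom is doubtful, and $G$ the set of pairs that are always free. We have shown that
$$|H|\le\ba^r(\ka E_{r-1}+g),\qquad|D|\le\ba^r(E_{r-1}+g).$$
Let $\hat r$ be the first level with $E_{r-1}+g>\nu s_{r-1}/16$, or $r(\da)+1$ if there is none. For $r_0\le r<\hat r$, Lemma \ref{quota} gives $|G|\ge\nu s_{r-1}\ba^r/16\ge N_r$.

Let $D'$ consist of the elements of $D$ that precede the $N_r$-th element of $G$ in priority. For any state in $\cB(\xi,\da)$, the accepted free vertices are a subset of $D'$ together with an initial segment of $G$. The length of this segment varies by at most $|H|+|D'|$. Hence
$$E_r\le E_{r-1}+2\ba^{-r}(|H|+|D'|).$$
The sets $D$ and $G$ depend only on the priorities of lower levels. So the conditional expectation of $|D'|$ is at most $|D|N_r/|G|\le16\ka|D|/\nu$, and that of $E_r$ is at most $(1+C_1\ka)E_{r-1}+Cg$. Put $E=E_{\hat r-1}$. Its mean over $\xi$ and the priorities is at most
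$$Cr(\da)e^{C_1\ka r(\da)}\da^{1/2}\le C\da^{8\theta}.$$
The symbols of length at least $\hat r$ have mass $s_{\hat r-1}\le s_{r(\da)}+C(E+g)$, whose mean is also at most $C\da^{8\theta}$.

\emph{Names.} Let $r<\hat r$. After stage $k$, the number of unnamed vertices of a block is the excess, if any, of the number of addresses in the block over its size. Its expectation is at most $2^{k/2}$, and it is zero if there is only one block. So the expected unnamed proportion is at most $2^{1-k/2}$.

A name given by stage $k$ can be doubtful only if its block contains the address of a pair with doubtful acceptance or geometry. Summing over the levels, the doubtful symbols of length less than $\hat r$ have expected mass at most $2^{1-k/2}+2^{k+1}(E+r(\da)g)$. Take $2^k$ comparable to $\da^{-4\theta}$. Including twins at most doubles the mass, so the mean mass of the unstable symbols is at most $C\da^{2\theta}$.

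Multiply by $\da^{-\theta}$ and sum over $\da=2^{-i}$. The sum has expectation at most $C$, so it is at most $C$ for some choice of priorities and addresses. Now apply Proposition \ref{renew}(iii).
\end{proof}

\section{Synchronization}

Two nearby states that follow the same stable symbols keep their distance in the isometric directions. We now change the bits of some twins so that the new symbols bring such states together.

For each $j\ge j_0$ choose a length such that the unprotected symbols of that length have mass between $c\da_j^\zeta$ and $C\da_j^\zeta$. Call these symbols \emph{$j$-markers}. Put $\tau_j=\lceil\da_j^{-\zeta/10}\rceil$. We take $j_0$ so large that the chosen lengths are distinct and $\sum_{j\ge j_0}C\tau_j\da_j^\zeta\le1/2$.

If $z_n$ is a $j$-marker, a \emph{$j$-attempt} runs over the indices $n,\dots,n+\tau_j$. It is cut short if another $j$-marker occurs. The attempt carries an element $e\in W$, initially
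$$e=[w_n]_{\da_{j-1}}-[w_n]_{\da_{j+1}}.$$
At each of its indices $k$, first replace $e$ by $\ap^{r(z_k)}e$. The attempt then \emph{flips} $z_k$ if it has not yet succeeded, it has made fewer than $f_j$ flips, and $z_k=(j,d,i,b)$ with $d=[e]_{\da_{j+1}}$. In that case:
\begin{itemize}
\item if $b=1$, replace $e$ by $e-d$ and say that the attempt has \emph{succeeded};
\item if $b=0$, replace $e$ by $e+d$.
\end{itemize}
Thus a flip either nearly cancels $e$ or nearly doubles it. We always have $|e|\le\Da_j$, and after success $|e|\le\da_{j+1}$.

Let $\tilde z_k$ be the twin of $z_k$ if $z_k$ is flipped, and let $\tilde z_k=z_k$ otherwise. This recoding is finitary, and it preserves lengths, markers and special symbols. Given $\cF_k$, the map $z_k\mapsto\tilde z_k$ is an involution preserving $\pi$. Therefore $\tilde z_k$ has law $\pi$ and is independent of $\cF_k$.

It follows that $(\tilde z_k)_{k\ge-n}$ is an independent sequence which is independent of $\oa_{-n}$. By Proposition \ref{renew}(iii) and the invariance of the measure on $\Oa$, it is also independent of $\oa_0$. Letting $n\to\infty$, we get that
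\begin{equation}\label{prod}
\text{$\tilde z$ has law $\pi^\Z$ and is independent of $\oa_0$.}
\end{equation}

The course of an attempt is determined by its initial value $e$ and by $\tilde z$. Call a $j$-marker at $n$ \emph{effective} if, for the given $\tilde z$ and without being cut short, the attempt would succeed from every initial value arising from a point in the $\da_{j-1}$-cell of $w_n$.

By Lemma \ref{model}(iii) there are at most $\da_j^{-3C_0\eta}$ such values. For each of them, a step at which flips are still allowed is a flip with probability at least $\da_j^{\zeta/20}$, by Lemma \ref{prot}(iii). A flip succeeds with probability $1/2$. So, given a $j$-marker at $n$, the probability that it is not effective is at most
\begin{equation}\label{eff}
\da_j^{-3C_0\eta}\Bigl(2^{-f_j}+\bigl(1-\tfrac12\da_j^{\zeta/20}\bigr)^{\tau_j}\Bigr)\le2\da_j^\eta .
\end{equation}

Divide the non-negative integers into consecutive intervals $I_J,I_{J+1},\dots$ with $|I_j|=\lceil\da_j^{-\zeta}\log(1/\da_j)\rceil$. Put $\eps_j=\da_j\log^2(1/\da_j)$. When dealing with $I_j$, let $\Da$ be the power of $2$ in $[4\Da_{j-1},8\Da_{j-1})$. For small $\eta$ we have $\Da\le\da_j^{9/10}$. Call an $i$-marker \emph{coarse} if $\da_{i+1}\ge\Da^{1/2}$, and \emph{leading} if $i\in\{j-1,j\}$. Leading markers are not coarse.

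We say that $I_j$ is \emph{regular} if the following hold.
\begin{enumerate}
\item[(a)] For all $n\in I_j$, the symbol $z_n$ is $\Da$-stable for $\xi_n$.
\item[(b)] $I_j$ contains a $j$-marker and no $i$-marker with $i>j$.
\item[(c)] Every leading marker in $I_j$ is effective. The next $\tau_j$ indices lie in $I_j$, and any markers among them are coarse.
\item[(d)] At each $i$-marker $n\in I_j$, the point $w_n$ is $\eps_j$-deep in its $\da_{i-1}$-cell. In its $\da_{i+1}$-cell it is $\Da$-deep if the marker is coarse, $\eps_j$-deep if $i\le j-2$, and $\eps_{j+1}$-deep if $i=j-1$.
\end{enumerate}

\begin{lemma}\label{reg}
For large $J$, the probability that all $I_j$ are regular is at least $3/4$.
\end{lemma}

\begin{proof}
We ignore constants and powers of $\log(1/\da_j)$. By Lemma \ref{stable}, (a) fails with probability at most $\da_j^{9\theta/10-\zeta}$. Condition (b) fails with probability at most $\da_j^c+\da_j^{\zeta\eta}$.

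The expected number of leading markers is at most $\da_j^{-\zeta\eta}$. The markers that are not coarse have mass at most $\da_j^{2\zeta/5}$. So by independence and \eqref{eff}, (c) fails with probability at most
$$\da_j^{-\zeta\eta}\bigl(\da_{j-1}^\eta+\tau_j\da_j^{2\zeta/5}\bigr)+\tau_j\da_{j-1}^\zeta .$$

For (d) we use Lemma \ref{model}(iv), together with the facts that $w_n$ has bounded density and is independent of $z_n$. The condition on coarse markers contributes $\da_j^{-\zeta}\Da^{1/2}$. The conditions on leading markers contribute $\da_j^{-\zeta\eta}\da_j^{\eta/(1+\eta)}$. The rest contribute
$$\sum_{i\le j-2}\da_j^{-\zeta}\da_i^\zeta\,\frac{\da_j}{\da_{i+1}}\le j\,\da_{j-2}^{\eta(1-2\zeta)}.$$
Every term is bounded by a fixed positive power of $\da_j$, with constants independent of $J$. Summing over $j\ge J$ proves the lemma.
\end{proof}

\begin{lemma}\label{sync}
Let $x\in X_1$ have all $I_j$ regular, and let $n\in I_j$. There are $k$ and $\eps>0$ with the following property. Suppose that $x'\in X_1$ satisfies:
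\begin{enumerate}
\item[(i)] $w_0$ and $w'_0$ lie in the same $\da_J$-cell, and $\tilde z=\tilde z'$ on $[0,n]$;
\item[(ii)] for neither point does an attempt started before $0$ make a flip in $[0,n]$;
\item[(iii)] $|a(S^i\oa'_0)-a(S^i\oa_0)|<\eps$ for $0\le i\le k$.
\end{enumerate}
Then $|w'_n-w_n|\le4\Da_{j-1}$.
\end{lemma}

\begin{proof}
First suppose that $\oa'_0=\oa_0$. We show by induction that the distance $|w'-w|$ is at most $\eps_j/2$ at the beginning of each $I_j$, and at most $3\Da_{j-1}$ throughout $I_j$.

Call an attempt \emph{shared} if it has the same initial value for $x$ and $x'$. Shared attempts make the same flips. By (a), a step with equal symbols replaces $w'-w$ by $\ap^r(w'-w)$, and so does not increase the distance. A step at which the symbols are twins with bits $b$ and $b'$ replaces it by $\ap^r(w'-w)-(b'-b)h_W$.

While the distance is at most $\eps_j$, the $i$-markers with $i\le j-2$ start shared attempts, by (d). Now consider a leading $i$-marker reached at distance at most $\eps_j$. By (d) the two points lie in the same $\da_{i-1}$-cell. Let $e$ and $e'$ be the elements carried by the two attempts, and put
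$$\psi=(w'+e')-(w+e).$$
Initially $|\psi|\le2\da_{i+1}$. As long as the other running attempts are shared, each step replaces $\psi$ by $\ap^r\psi$ or by $\ap^r\psi-(b'-b)(h_W+d)$. The bits differ at most $2f_i$ times, and $|h_W+d|\le\da_{i+1}$. Hence $|\psi|\le(2f_i+2)\da_{i+1}$, and the distance stays below $|\psi|+2\Da_i\le3\Da_{j-1}$.

By (c) any marker met during this attempt is coarse, so by (d) it does start a shared attempt. By (c) again, both $i$-attempts succeed. When they end, the distance is at most $(2f_i+4)\da_{i+1}\le\eps_{i+1}/2$.

Thus each $(j-1)$-attempt before the first $j$-marker returns the distance to at most $\eps_j/2$. The first $j$-attempt reduces it to at most $\eps_{j+1}/2$. From then on the $(j-1)$-attempts are shared, by (d), and each further $j$-attempt again ends at distance at most $\eps_{j+1}/2$. This completes the induction.

Only finitely many steps precede $n$, and each involves finitely many values of $a$. Every use of (a) and (d) had room to spare. So the argument persists under the errors allowed by (iii), when $k$ is large and $\eps$ is small.
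\end{proof}

\begin{proposition}\label{global}
If the dual of $Y$ is of global type, then $\Oa\times_aY$ splits with fiber a Bernoulli shift on a finite alphabet, of entropy $\log\ba$.
\end{proposition}

\begin{proof}
We first show that $w_0$ is a finitary function of $(\oa_0,\tilde z)$. Call the index $0$ \emph{quiet} if for every $j$ there is no $j$-marker in $[-\tau_j,-1]$. This has probability at least $1/2$.

By Lemma \ref{reg} there is a $\da_J$-cell $P$ such that, with positive probability, $0$ is quiet, $w_0\in P$ and all $I_j$ are regular. Let $\mathcal G$ be the set of $(\oa_0,(\tilde z_k)_{k\ge0})$ given which this event has positive conditional probability. By \eqref{prod}, the event
$$\mathcal E:\qquad0\text{ is quiet},\quad\tilde z_{-1}=\sigma_P,\quad(\oa_0,(\tilde z_k)_{k\ge0})\in\mathcal G$$
has positive probability. By ergodicity, for almost every $x$ it occurs at infinitely many indices $-n$.

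Fix such an index, with $n\in I_j$. By the definition of $\mathcal G$ there is a quiet reference point starting in $P$, with all intervals regular, whose data are $(\oa_{-n},(\tilde z_k)_{k\ge-n})$.

Let $x'$ belong to a suitable set of full measure, and let its $(\oa'_0,\tilde z')$ be close to that of $x$. Then $z'_{-n-1}=\sigma_P$, so $w'_{-n}\in P$. Only finitely many $i$ occur as first entries of twins in $\tilde z_{[-n,0]}$. Since $\tilde z'$ agrees with $\tilde z$ on a long interval, for these $i$ no earlier $i$-attempt of $x'$ is running at $-n$. Also $a$ and $S^{\pm1}$ are finitary. So Lemma \ref{sync} compares both $x$ and $x'$ with the reference point, and gives $|w'_0-w_0|\le8\Da_{j-1}$. As $j$ can be arbitrarily large, $w_0$ is a finitary function of $(\oa_0,\tilde z)$.

The same now holds for every $w_n$. Hence it holds for the initial values of all attempts, for the symbols $z_n$, and for the vertices that they name. The vertices for $n\ge0$ give nested tiles containing $u$, of known positions and with diameters tending to zero. Thus $x\mapsto(\oa_0,\tilde z)$ has a finitary inverse on $X_1$.

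Let $Z$ be the tower of height $r(\tilde z_0)$ over the shift on $(\Sigma^\Z,\pi^\Z)$. The system $X$ is the tower of the same height over $X_1$. So by \eqref{prod} it splits with fiber $Z$.

The system $Z$ is a Markov chain on the states $(\sigma,i)$, $0\le i<r(\sigma)$. It is mixing, since $N_r>0$ for all large $r$. Since $s_r\le C(1-\ka)^r$, its return times decay exponentially and its state partition has finite entropy. Its entropy is $\log\ba$ by Abramov's formula. Rudolph's Theorem finishes the proof.
\end{proof}

\section{The finitary Bernoulli theorem}

We now put the two types of modules together.

\begin{theorem}\label{main}
Let $\ap$ be an ergodic automorphism of a compact metrizable abelian group $K$. Then there is a Bernoulli shift $B$ such that, for every base $\Oa$ and every finitary map $a\colon\Oa\to K$, the skew product $\Oa\times_aK$ splits with fiber $B$. In particular, $\ap$ is finitarily isomorphic to $B$.
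\end{theorem}

\begin{proof}
If the dual of $K$ is of global type, this follows from Proposition \ref{global} and the Keane--Smorodinsky Theorem.

Next let the dual of $Y$ be one of the quotients of free type in Lemma \ref{filt}. Then $Y$ has a quotient $Y'$ whose dual is of free type, with a kernel whose dual is of global type. By Lemma \ref{section}, $\Oa\times_aY$ is a skew product with this kernel over the base $\Oa\times_aY'$. By Proposition \ref{global} it is therefore finitarily isomorphic over $\Oa$ to
$$(\Oa\times_aY')\times B'=(\Oa\times B')\times_aY',$$
where $B'$ is a non-trivial Bernoulli shift on a finite alphabet. Proposition \ref{free} applies to the base $\Oa\times B'$. Thus $\Oa\times_aY$ splits with fiber $B'\times[0,1]^\Z$.

In general let $K_n$ be the dual of the module $M_n$ of Lemma \ref{filt}. By Lemma \ref{section}, $\Oa\times_aK_{n+1}$ is a skew product over $\Oa\times_aK_n$ with the dual of $M_{n+1}/M_n$. By the two cases above it splits with a Bernoulli fiber $B_n$, which does not depend on $\Oa$ or $a$. We obtain compatible finitary isomorphisms of $\Oa\times_aK_n$ with $\Oa\times B_0\times\cdots\times B_{n-1}$. Their inverse limit is a finitary isomorphism of $\Oa\times_aK$ with $\Oa\times B$, where $B=\prod_nB_n$.
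\end{proof}

\begin{corollary}\label{class}
Let $\ap$ be an ergodic automorphism of a compact metrizable abelian group $K$.
\begin{enumerate}
\item[(1)] If $K$ is finite-dimensional and $\ap$ has finite entropy, then $\ap$ is finitarily isomorphic to every Bernoulli shift of the same entropy on a finite alphabet.
\item[(2)] If $\ap$ has infinite entropy, then it is finitarily isomorphic to the shift on $[0,1]^\Z$.
\end{enumerate}
In particular, two ergodic automorphisms of tori or solenoids are finitarily isomorphic if and only if they have equal entropy.
\end{corollary}

\begin{proof}
In (1) there is no quotient of free type. Each quotient in a number field adds to the dimension, and each quotient in $\F_p(t)$ adds $\log p$ to the entropy. So the chain in Lemma \ref{filt} is finite, $B$ has a finite alphabet, and the Keane--Smorodinsky Theorem applies.

In (2) it is enough to make the alphabet non-atomic. This is already so if there is a quotient of free type. Otherwise collect the $B_n$ into finite products of entropy at least $\log2$. Replace each product by a Bernoulli shift of the same entropy whose letters have probability at most $1/2$.
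\end{proof}

\begin{corollary}
Let $\ap$ be an ergodic automorphism of $\T^n$. Then there are finitely many disjoint open sets whose union has full measure and which form an independent generating partition for $\ap$.
\end{corollary}

\begin{proof}
Pull back the partition by the zero coordinate under the isomorphism of Corollary \ref{class}(1). Its atoms are relatively open in a set of full measure, and that set is dense.
\end{proof}

For abelian groups we can now strengthen the conclusion of \cite{Ra} that an ergodic action contains an automorphism which is mixing of all orders.

\begin{corollary}
Let $\Gamma$ be a finitely generated abelian group of automorphisms of a compact metrizable abelian group $K$. Suppose that the closed subgroups invariant under the centralizer of $\Gamma$ in ${\rm Aut}(K)$ satisfy the descending chain condition. Then the following are equivalent:
\begin{enumerate}
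\item[(1)] $\Gamma$ is ergodic on $K$;
\item[(2)] some element of $\Gamma$ is finitarily isomorphic to a Bernoulli shift.
\end{enumerate}
\end{corollary}

\begin{proof}
If (1) holds, then $\Gamma$ contains an ergodic automorphism by Theorem 4.1 of \cite{Ra}, and Theorem \ref{main} applies. The converse is clear.
\end{proof}

\begin{remark}
Corollary \ref{class} omits only infinite-dimensional groups with an ergodic automorphism of finite entropy. Such examples exist only if Lehmer's conjecture is false (cf. \cite{Li1}). Theorem \ref{main} covers them, but with an infinite product of finite sets as the alphabet. Non-abelian compact groups are not treated here.
\end{remark}

\end{document}
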